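\documentclass[12pt]{amsproc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\ops}{\operatorname{ops}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\bR}{\underline{R}}
\newcommand{\mm}[1]{\langle #1\rangle}
\newcommand{\ot}{\otimes}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hV}{\widehat{V}}

\title{On the Arithmetic Complexity of Thin Matrix Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the number of arithmetic operations, additions included, needed to multiply an $n\times n^{\beta}$ matrix by an $n^{\beta}\times n$ matrix. Coppersmith's algorithm of 1982 uses $n^{2}$ times a power of $\log n$ for small $\beta$, and the bound $n^{2+o(1)}$ is now known for $\beta\le1/2$.

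We prove that $O(n^{2})$ operations suffice over every field and for every $\beta<1/2$. This is optimal, since the product has $n^{2}$ entries. As a consequence, multiplying a square matrix by $n^{0.49}$ vectors costs only a constant times as much as multiplying it by one vector.

The proof rests on a linear-size circuit, built from expander graphs, that evaluates a Kronecker power on inputs of low degree. We use it to turn border rank $(1+o(1))n^{2}$ into total cost $O(n^{2})$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The product of an $n\times k$ matrix and a $k\times n$ matrix is called thin when $k$ is a small power of $n$. Fast algorithms for such products underlie the polynomial method in algorithm design \cite{Wil14} and the recent algorithms for 3SUM and shortest paths \cite{AV26}. The product has $n^{2}$ entries, and the basic question is how closely its cost can approach this number.

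Brockett and Dobkin \cite{BD76} showed that $n^{2}+o(n^{2})$ multiplications suffice for $k=\log n$. Coppersmith \cite{Cop82} reached $k=n^{0.172}$ with $O(n^{2}\log^{2}n)$ multiplications, and his algorithm uses $n^{2}(\log n)^{O(1)}$ operations in all \cite{Wil14}. Later work enlarged the range while allowing $n^{2+o(1)}$ operations. The exponent of $k$ rose to $0.294$ \cite{Cop97}, then through \cite{LG12,LU18} to $0.321$ \cite{VXXZ24}, and recently to $0.465$ \cite{OAIb}. Starting from OpenAI's bound $\omega\le9/4$ \cite{OAIa}, Uzna\'nski \cite{Uzn26} obtained the exponent $1/2$, which holds over every field \cite{ABZ26}. The bilinear complexity of thin products, which counts multiplications alone, is the subject of the recent preprint \cite{Opt26}. To our knowledge, a bound $O(n^{2})$ on the total number of operations has not been obtained for $k=n^{\beta}$ with any $\beta>0$.

The difficulty lies in the additions. Fast algorithms iterate a fixed identity about $\log n$ times, and each level of the recursion passes over an array as large as the output. Thus even an identity with one multiplication per output leads to $n^{2}\log n$ operations. We show that, in a suitable situation, many instances of the recursion can share these passes. Each instance performs only a bounded number of them, and an erasure code supplies the terms that it misses.

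\subsection*{Main results}
Our main result is Theorem \ref{thm:main}: for every field and every $\beta<1/2$, there are arithmetic circuits that multiply an $n\times\lfloor n^{\beta}\rfloor$ matrix by an $\lfloor n^{\beta}\rfloor\times n$ matrix with
\[
O(n^{2})\quad\text{operations.}
\]
Apart from its endpoint, this is the whole range in which the bound $n^{2+o(1)}$ is known. The same bound holds for the product of a square matrix and a thin one (Corollary \ref{cor:shapes}).

Two intermediate statements may be useful elsewhere. Proposition \ref{prop:eval} is the linear-size evaluation circuit mentioned above. Theorem \ref{thm:transfer} converts any border rank bound $(1+o(1))n^{2}$ in this range into a total cost $O(n^{2})$, at an arbitrarily small loss in $\beta$. The border rank bound to which we apply it comes from the method of \cite{OAIa,Uzn26}, with the number of outputs tracked up to a factor $1+o(1)$. We prove that bound in full, but our claim of novelty concerns the total number of operations.

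\subsection*{Content of the paper}
Section \ref{sec:prelim} fixes notation and recalls two known results. Section \ref{sec:eval} constructs the evaluation circuit. In Section \ref{sec:thin} we apply it twice and obtain the bound $O(n^{2})$ for one small positive $\beta$. Section \ref{sec:transfer} uses this case as a subroutine to prove Theorem \ref{thm:transfer}. Section \ref{sec:half} establishes the border rank bound and completes the proof. Section \ref{sec:final} treats the other shapes. The appendices contain proofs of two standard facts about matrices.

\section{Bilinear maps}\label{sec:prelim}

Let $\F$ be a field. Logarithms are to base $2$, $H$ is the Shannon entropy, and $[t]=\{1,\dots,t\}$. A \emph{bilinear map} $T$ is a finite list of bilinear forms, its \emph{outputs}, in two groups of variables $x,y$. We write $|T|$ for the number of outputs. We write $\ops(T)$ for the least number of additions, subtractions, multiplications and multiplications by constants in a straight-line program computing $T$. The product of an $m\times k$ and a $k\times n$ matrix is denoted by $\mm{m,k,n}$.

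Attaching a variable $z$ to each output turns $T$ into a trilinear form with three \emph{legs} $x,y,z$. We write $T\op$ for the result of exchanging the legs $x$ and $y$, and $L\odot T$ for the direct sum of $L$ copies of $T$.

We say that $S$ \emph{degenerates} to $T$, written $S\unrhd T$, if linear substitutions on the three legs, with coefficients in $\F[\eps,\eps^{-1}]$, turn $S$ into $T+\eps T_{1}+\dots+\eps^{q}T_{q}$. The border rank $\bR(T)$ is the least $r$ with $r\odot\mm{1,1,1}\unrhd T$. Degeneration is transitive and compatible with $\oplus$ and $\ot$ \cite[Chapter 15]{BCS97}. If the variables of $S$ carry integer weights and no monomial of $S$ has negative total weight, then $S$ degenerates to its part of weight zero. The \emph{efficiency} of $S\unrhd T$ is $|T|/|S|$.

A sum $T=\sum_{h}T_{h}$ is a \emph{sum along a leg} if the summands share their variables on that leg and have pairwise disjoint variables on each of the other two. In this situation $D_{N}$ denotes the dot product of length $N$ on the other two legs. Thus $D_{N}=\mm{1,1,N}$ for a sum along $x$, and $D_{N}=\mm{1,N,1}$ for a sum along $z$. The next lemma is the separation lemma of \cite[Proposition 3.1]{OAIa}, with the number of copies found by L\"u \cite{Lu26}.

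\begin{lem}\label{lem:sep}
Let $\F$ be infinite and let $T=\sum_{h=0}^{M-1}T_{h}$ be a sum along a leg. Then $(M+N-1)\odot T\unrhd\bigoplus_{h}T_{h}\ot D_{N}$.
\end{lem}

\begin{proof}
By symmetry let the leg be $x$. The form $\sum_{0\le g<M,\,0\le u<N}x_{g}y_{u}z_{g+u}$ has rank $M+N-1$, by evaluation and interpolation. Tensor it with $T$. Give weight $g^{2}$ to the $x$-variables of index $g$. In the summand $h$, give weight $h^{2}+2hu$ to the $y$-variables of index $u$ and weight $-2hv$ to the $z$-variables of index $v$. Every monomial has $v=g+u$, hence total weight $(g-h)^{2}$. The part of weight zero is the required direct sum.
\end{proof}

We also use the following result; see \cite{Uzn26} and, for arbitrary fields, \cite[Corollary 4.17]{ABZ26}.

\begin{thm}\label{thm:known}
For every $\eta>0$ one has $\ops\mm{n,\lfloor\sqrt{n}\rfloor,n}=O(n^{2+\eta})$.
\end{thm}

\section{Evaluation in linear time}\label{sec:eval}

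Fix $0<\theta\le1$. Let $d$ be the least integer with $(1-\theta/2)^{d}\le10^{-5}$, and put
\[
\delta=\delta(\theta)=\min\Big\{\frac{\theta}{4e},\frac{1}{8d}\Big\}.
\]
Let $\Omega$ and $\Gamma$ be disjoint finite sets, with $Q=|\Omega|$ and $|\Gamma|\le\delta Q$. The letters of $\Gamma$ are called \emph{special}. For $\omega\in\Omega$ let $v_{\omega}\in\F^{\Omega}$ be the standard basis vector, and for $\gamma\in\Gamma$ let $v_{\gamma}\in\F^{\Omega}$ be arbitrary. A word $w$ of length $t$ over $\Omega\cup\Gamma$ defines the vector $v_{w}=v_{w_{1}}\ot\dots\ot v_{w_{t}}\in\F^{\Omega^{t}}$.

Let $\W(t,j)$ be the set of words of length $t$ with at least $j$ special letters. For $j\ge\theta t/2$, the estimate $\binom{t}{l}\le(et/l)^{l}$ gives
\begin{equation}\label{eq:count}
|\W(t,j)|\le Q^{t}\sum_{l\ge j}\binom{t}{l}\delta^{l}\le Q^{t}\sum_{l\ge j}2^{-l}=2^{1-j}Q^{t}.
\end{equation}
We consider the linear map
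\[
\ev_{t,j}:\F^{\W(t,j)}\longrightarrow\F^{\Omega^{t}},\qquad c\longmapsto\sum_{w}c_{w}v_{w}.
\]
The usual algorithm treats the $t$ tensor factors one after the other, and so makes $t$ passes over the data.

\begin{prop}\label{prop:eval}
For $j=\lceil\theta t\rceil$, the map $\ev_{t,j}$ can be computed with $O(Q^{t})$ linear operations. The constant depends only on $\theta$ and $Q$.
\end{prop}

\begin{proof}
We may assume that $t$ is large and that $\Gamma\ne\emptyset$, so that $Q\ge8$. Put $s=\lfloor\theta t/4\rfloor$. For $0\le i\le2s$, an \emph{instance of level $i$} is one evaluation of $\ev_{t-i,j-i}$. Fix $i<2s$ and write $t'=t-i$, $j'=j-i$. Then $j'\ge\theta t/2$, so \eqref{eq:count} applies to $\W(t',j')$. We describe two ways of passing to level $i+1$.

\emph{Slicing.} Fix the first coordinate of the output to be $\omega$. The resulting slice is an instance of level $i+1$, with coefficients
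\[
c_{\omega w}+\sum_{\gamma\in\Gamma}v_{\gamma}(\omega)\,c_{\gamma w},
\]
where undefined coefficients are zero. Thus one instance of level $i$ reduces to $Q$ instances of level $i+1$, at cost $O(|\W(t',j')|)=O(2^{-\theta t/2}Q^{t'})$.

\emph{Sharing.} We claim that $G=(t')^{d}$ instances of level $i$ reduce to at most $GQ/4$ instances of level $i+1$, at cost $O(GQ^{t'})$. Index the given coefficient vectors $c^{\mathbf p}$ by the tuples of positions $\mathbf p=(p_{1},\dots,p_{d})\in[t']^{d}$. For $w\in\W(t',j')$ let
\[
B_{w}=\{\mathbf p:\text{none of }w_{p_{1}},\dots,w_{p_{d}}\text{ is special}\}.
\]
Then $|B_{w}|\le(1-\theta/2)^{d}G\le10^{-5}G$. Let $E$ be the $G\times\lfloor G/8\rfloor$ matrix of Lemma \ref{lem:expander}, which has at most four nonzero entries in each row. By that lemma, for each $w$ we can compute with $O(G)$ linear operations scalars $g^{l}_{w}$, $1\le l\le\lfloor G/8\rfloor$, such that
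\[
\tilde c^{\,\mathbf p}_{w}:=c^{\mathbf p}_{w}-\sum_{l}E_{\mathbf p,l}\,g^{l}_{w}
\]
vanishes for every $\mathbf p\in B_{w}$. All the $g^{l}$ and $\tilde c^{\,\mathbf p}$ together cost $O(G|\W(t',j')|)=O(GQ^{t'})$, and
\begin{equation}\label{eq:share}
\ev_{t',j'}(c^{\mathbf p})=\sum_{l}E_{\mathbf p,l}\ev_{t',j'}(g^{l})+\ev_{t',j'}(\tilde c^{\,\mathbf p}).
\end{equation}

Only words with a special letter in one of the positions $p_{1},\dots,p_{d}$ contribute to the last term. Group them by the first such position in this list and by the letter $\gamma$ found there. Each group contributes the tensor product of $v_{\gamma}$, in that position, with the result of one instance of level $i+1$. Hence \eqref{eq:share} expresses each output entry through at most $4+d|\Gamma|$ entries of the new instances. After slicing the instances $g^{l}$, the number of instances of level $i+1$ is at most $GQ/8+d|\Gamma|G\le GQ/4$. This proves the claim.

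\emph{The schedule.} We first slice $s$ times. This costs $O(s2^{-\theta t/2}Q^{t})$ and produces $Q^{s}\ge t^{d}$ instances of level $s$.

We then share $s$ times, completing the last group of instances with zeros. If there are at most $K$ instances, where $K\ge G$, they form at most $2K/G$ groups and give at most $KQ/2$ instances of the next level. So there are at most $2^{-i}Q^{s+i}$ instances of level $s+i$. Processing them costs $O(2^{-i}Q^{t})$, and these costs add up to $O(Q^{t})$.

Finally, we evaluate each instance of level $2s$ one factor at a time, with $O(t(Q+|\Gamma|)^{t-2s})$ operations. The total is $O(t2^{-s}(1+\delta)^{t}Q^{t})$, which is $O(Q^{t})$ because $\log(1+\delta)<\theta/4$.
\end{proof}

The use of a sparse matrix to pass to a smaller problem of the same kind is modelled on the linear-time codes of Spielman \cite{Spi96}.

\section{Very thin products}\label{sec:thin}

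In this section $Q=|\Omega|$ is a fixed power of $2$ with $Q\ge\max\{2^{24},1/\delta(1/8)\}$. A function on $\Omega^{t}$ is \emph{narrow} if it is independent of at least $t/8$ specified coordinates. Its \emph{table} lists its values as a function of the other coordinates.

\begin{cor}\label{cor:narrow}
A sum of narrow functions on $\Omega^{t}$, given by tables with at most $Q^{t}$ entries in all, can be evaluated on the whole of $\Omega^{t}$ with $O(Q^{t})$ linear operations.
\end{cor}

\begin{proof}
Take $\theta=1/8$ and one special letter $*$, with $v_{*}=(1,\dots,1)$. Each table entry is the coefficient of a word with at least $t/8$ stars. Add up the entries that belong to the same word and apply Proposition \ref{prop:eval}.
\end{proof}

For every large multiple $t$ of $8$ we fix a family $\mathcal S_{t}$ of $2^{t/8}$ subsets of $[t]$, each of size $t/2$, such that
\[
|S\setminus S'|\ge t/8\qquad\text{for distinct }S,S'\in\mathcal S_{t}.
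\]
It can be chosen greedily, because each set excludes at most $\sum_{i<t/4}\binom{t}{i}\le2^{0.82t}$ of the $\binom{t}{t/2}$ candidates.

\subsection{Sums of outer products}
We first add up many outer products, each of which splits the coordinates into rows and columns in its own way.

\begin{lem}\label{lem:outer}
For each $S\in\mathcal S_{t}$ let $x_{S}$ be a function of the coordinates in $S$ and $y_{S}$ a function of the other coordinates, their values being the inputs. Then $\sum_{S}x_{S}y_{S}$ can be evaluated on $\Omega^{t}$ with $O(Q^{t})$ linear operations and $(1+o(1))Q^{t}$ products of a linear form in $x$ by a linear form in $y$.
\end{lem}

\begin{proof}
We have
\[
\sum_{S}x_{S}y_{S}=\Big(\sum_{S}x_{S}\Big)\Big(\sum_{S}y_{S}\Big)-\sum_{S\ne S'}x_{S}y_{S'}.
\]
The function $x_{S}y_{S'}$ is independent of the coordinates in $S'\setminus S$, so it is narrow. The tables of all these functions have at most $2^{t/4}Q^{7t/8}\le2^{-t}Q^{t}$ entries, and each entry is one product. The functions $x_{S}$ and $y_{S}$ are narrow as well. Apply Corollary \ref{cor:narrow} to the three sums on the right, then multiply and subtract pointwise.
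\end{proof}

\subsection{Recovering the individual products}
Let $s$ be a large multiple of $8$, and put
\begin{equation}\label{eq:base}
k=2^{s/8},\qquad G=Q^{s},\qquad t=8s\log Q,\qquad m=Q^{t/2}.
\end{equation}
The numbers $k,G,m$ are powers of $2$ whose exponents are proportional to $s$.

\begin{prop}\label{prop:base}
The map $G\odot\mm{m,k,m}$ can be computed with $O(Gm^{2})$ operations, and its rank is $(1+o(1))Gm^{2}$ as $s\to\infty$.
\end{prop}

\begin{proof}
Index the $G$ products by $u\in\Omega^{s}$. Since $G=2^{t/8}$, we can write $\mathcal S_{t}=\{S_{u}:u\in\Omega^{s}\}$. Index the rows of the $u$-th product by $\Omega^{S_{u}}$ and its columns by $\Omega^{[t]\setminus S_{u}}$. The product then becomes a function $\sum_{c=1}^{k}x_{u,c}y_{u,c}$ on $\Omega^{t}$.

Call a linear combination of the functions $x_{u,c}y_{u,c}$ \emph{simple} if it involves at most one $c$ for each $u$. Lemma \ref{lem:outer} evaluates any simple combination, once its coefficients have been absorbed into the $x_{u,c}$ at cost $Gm\le Q^{t}$.

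Write $\mathcal S_{s}=\{U_{1},\dots,U_{k}\}$, so that $|U_{c}\cap U_{c'}|\le3s/8$ for $c\ne c'$. For $p,u\in\Omega^{s}$ let $\Delta(p,u)\subseteq[s]$ be the set of positions where $p$ and $u$ differ, and put
\[
f_{c}(p,u)=\sum_{|I|\le3s/8}(-1)^{|I|}\,\mathbf 1\big[I\subseteq\Delta(p,u)\subseteq U_{c}\big].
\]
If $u=p$, then $f_{c}(p,u)=1$ for every $c$. If $0<|\Delta(p,u)|\le3s/8$, then $f_{c}(p,u)=0$, because the alternating sum over all subsets of $\Delta(p,u)$ vanishes. If $|\Delta(p,u)|>3s/8$, then at most one $U_{c}$ contains $\Delta(p,u)$. Therefore the last sum in the identity
\begin{equation}\label{eq:recover}
\sum_{c}x_{p,c}y_{p,c}=\sum_{c}\sum_{\substack{I\subseteq U_{c}\\|I|\le3s/8}}(-1)^{|I|}F_{c,I}(p)-\sum_{u\ne p}\sum_{c}f_{c}(p,u)\,x_{u,c}y_{u,c}
\end{equation}
is simple. Here
\[
F_{c,I}(p)=\sum_{u\,:\,I\subseteq\Delta(p,u)\subseteq U_{c}}x_{u,c}y_{u,c},
\]
which is simple too.

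As a function of $p$, the sum $F_{c,I}(p)$ is independent of the coordinates in $U_{c}\setminus I$, and there are at least $s/8$ of these. The tables of all the $F_{c,I}$ thus consist of at most $k2^{s}Q^{7s/8}\le2^{-s}G$ simple combinations. We evaluate these, and the last sum of \eqref{eq:recover} for each $p$, with $(1+o(1))G$ applications of Lemma \ref{lem:outer}. Then, for each point of $\Omega^{t}$, Corollary \ref{cor:narrow} in the variable $p$ gives all $G$ values of the first sum on the right of \eqref{eq:recover} with $O(G)$ linear operations. Since $Q^{t}=m^{2}$, both assertions follow.
\end{proof}

\begin{cor}\label{cor:thin}
There is an absolute integer $C\ge2$ such that $\ops\mm{N,\kappa,N}=O(N^{2})$ whenever $N\ge\kappa^{C}$.
\end{cor}

\begin{proof}
We may assume that $\kappa\ge2$. Take the least admissible $s$ in \eqref{eq:base} with $k\ge\kappa$. Then $Gm\le\kappa^{C}$ for an absolute constant $C$. Cut the output into $\lceil N/m\rceil^{2}\ge G$ blocks of size at most $m\times m$, and compute them $G$ at a time.
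\end{proof}

\begin{rem}
Multiplying sums and subtracting the cross terms is the principle of Pan's aggregation \cite{Pan80}. Complementary sets of coordinates appear in \cite{CKSU05}, and the reuse of cross terms is close to the graphs of \cite{AMS12}. Identity \eqref{eq:recover} can be read as a code in which every symbol has $k$ disjoint recovery sets, in the sense of \cite{FVY15}.
\end{rem}

\section{From border rank to arithmetic operations}\label{sec:transfer}

Throughout this section $1/\theta$ is an integer and $\delta=\delta(\theta)$. For a product $\mm{m,k,m}$ we let $\Omega$ be the set of its $Q=m^{2}$ output positions, and we use the notation of Section \ref{sec:eval}.

\subsection{Presentations}

\begin{defn}
A \emph{$\theta$-presentation} of $\mm{m,k,m}$ is an expression of its outputs as
\begin{equation}\label{eq:pres}
Z_{\omega}=s_{\omega}+\sum_{\gamma\in\Gamma}v_{\gamma}(\omega)\,s_{\gamma}\qquad(\omega\in\Omega),
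\end{equation}
where $|\Gamma|\le\delta Q$, the $s_{\omega}$ are bilinear forms of rank at most $m^{3\theta}$, and the $s_{\gamma}$ are arbitrary bilinear forms.
\end{defn}

A similar division into a private part and a few shared terms is used in \cite{AV26,KL26} to compute selected entries of a thin product. We shall need the following count. For a fixed $\boldsymbol\omega\in\Omega^{t}$,
\begin{equation}\label{eq:near}
\#\{w\notin\W(t,j):v_{w}(\boldsymbol\omega)\ne0\}\le2^{t}Q^{j},
\end{equation}
because such a word agrees with $\boldsymbol\omega$ outside its special positions.

\begin{lem}\label{lem:pres}
Let $\F$ be algebraically closed. If $m^{\theta}\ge8$ and $\bR\mm{m,k,m}\le(1+\delta)m^{2}$, then $\mm{m^{t},k^{t},m^{t}}$ has a $\theta$-presentation for some $t\ge1$.
\end{lem}

\begin{proof}
Put $T=\mm{m,k,m}$. There is a family $T_{\eps}=T+\eps T_{1}+\dots+\eps^{q}T_{q}$ of rank at most $(1+\delta)Q$ for $\eps\ne0$. Consider a nonzero value of $\eps$ for which the outputs of $T_{\eps}$ are linearly independent; this excludes finitely many values. The matrix expressing these outputs through the products has an invertible $Q\times Q$ submatrix $D$. Label its columns by $\Omega$ and the remaining columns by $\Gamma$. The output vector of $T_{\eps}$ is then $D\sum_{a\in\Omega\cup\Gamma}p_{a}v_{a}$ for suitable vectors $v_{\gamma}$, where each $p_{a}$ is a bilinear form of rank at most one.

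Let $t$ be a large multiple of $1/\theta$ and put $j=\theta t$. The output vector of $T_{\eps}^{\ot t}$ is $D^{\ot t}Y$, where $Y=\sum_{w}p_{w}v_{w}$ and $p_{w}=p_{w_{1}}\ot\dots\ot p_{w_{t}}$. By Lemma \ref{lem:kron} we can write $D^{\ot t}=S+R$, where $S$ has at most $2^{t}$ nonzero entries in each row and $R$ has rank at most $2^{-ct}Q^{t}$. Here $c>0$ depends only on $Q$.

Let $\mathcal H_{\eps}$ be the span of the coordinates of $RY$ and of the forms $p_{w}$ with $w\in\W(t,j)$. By \eqref{eq:count},
\[
\dim\mathcal H_{\eps}\le(2^{-ct}+2^{1-j})Q^{t}.
\]
By \eqref{eq:near}, each output of $T_{\eps}^{\ot t}$ is congruent modulo $\mathcal H_{\eps}$ to a form of rank at most $4^{t}Q^{j}$.

As in \cite{Bin80}, interpolation writes $T^{\ot t}$ as a linear combination of $T_{\eps}^{\ot t}$ for $qt+1$ such values of $\eps$. Let $\mathcal H$ be the sum of the corresponding spaces $\mathcal H_{\eps}$. For large $t$ we have $\dim\mathcal H\le\delta Q^{t}$. Each output of $T^{\ot t}$ is congruent modulo $\mathcal H$ to a form of rank at most
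\[
(qt+1)4^{t}m^{2\theta t}\le8^{t}m^{2\theta t}\le m^{3\theta t}.
\]
A basis of $\mathcal H$ provides the forms $s_{\gamma}$.
\end{proof}

\subsection{The algorithm}
Let $C$ be the constant of Corollary \ref{cor:thin}.

\begin{prop}\label{prop:algo}
Suppose that $\mm{m,k,m}$ has a $\theta$-presentation over $\F$, where $m^{\theta}\ge2$ and $k\le\sqrt{m}$. Then $\ops\mm{n,\lfloor n^{\beta}\rfloor,n}=O(n^{2})$ for
\[
\beta=\frac{\log k}{(1+8C\theta)\log m}.
\]
\end{prop}

\begin{proof}
Let $t$ be a multiple of $1/\theta$, and put $j=\theta t$, $\kappa=m^{8j}$ and $N=\kappa^{C}$. The numbers $m^{t}N$ form a geometric progression, and $(m^{t}N)^{\beta}=k^{t}$. By padding, it is enough to compute
\[
\mm{m^{t}N,k^{t},m^{t}N}=\mm{m,k,m}^{\ot t}\ot\mm{N,1,N}
\]
with $O(Q^{t}N^{2})$ operations. In other words, we evaluate $\mm{m,k,m}^{\ot t}$ with each $x$-variable replaced by a column of length $N$ and each $y$-variable by a row of length $N$.

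Write \eqref{eq:pres} as $Z=\sum_{a\in\Omega\cup\Gamma}s_{a}v_{a}$. Expand $Z^{\ot t}$ from left to right, and stop expanding a term as soon as it contains $j$ special letters. This gives
\begin{equation}\label{eq:stop}
Z^{\ot t}=\sum_{w\notin\W(t,j)}s_{w}v_{w}+\sum_{l=j}^{t}\ \sum_{w\in F_{l}}s_{w}v_{w}\ot Z^{\ot(t-l)}.
\end{equation}
The first sum is over words of length $t$, and $F_{l}$ is the set of words of length $l$ whose last letter is their $j$-th special one.

Fix a shortest decomposition of every $s_{a}$ into products $\lambda(x)\mu(y)$. For special $a$ it has at most $mk\le m^{2}$ terms. So if $w$ has length at most $t$ and at most $j$ special letters, then $s_{w}$ is a sum of at most $m^{3\theta t}m^{2j}=m^{5j}$ products.

\emph{The operands.} Let $w$ be such a word, of length $l$. For each of its products we apply the corresponding form $\lambda_{1}\ot\dots\ot\lambda_{l}$ to the first $l$ factors of the left input, obtaining an $m^{t-l}N\times k^{t-l}$ matrix. For each $l$ there are at most $(2Q)^{l}m^{5j}\le Q^{l}\kappa$ of these matrices, and each has at most $Q^{t-l}N$ entries. Every entry is a linear combination of $mk$ entries computed for length $l-1$. We treat the right input in the same way. The total cost is $O(tQ^{t}\kappa N)=O(Q^{t}N^{2})$.

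\emph{The first sum.} By \eqref{eq:near}, each of its $Q^{t}$ coordinates is a linear combination of at most $2^{t}Q^{j}m^{5j}\le\kappa$ products of a computed column by a computed row. After scaling the columns, this is one product $\mm{N,\kappa,N}$. It costs $O(N^{2})$ by Corollary \ref{cor:thin}.

\emph{The second sum.} For $w\in F_{l}$, evaluating $s_{w}\ot Z^{\ot(t-l)}$ is one product of format at most $\mm{m^{t-l}N,k^{t-l}\kappa,m^{t-l}N}$, whose operands have been computed. Its inner dimension is at most the square root of its outer one. Since $m^{t}N=2^{O(j)}$, Theorem \ref{thm:known} with a small enough $\eta$ bounds its cost by $O(2^{j/2}Q^{t-l}N^{2})$. By \eqref{eq:count} we have $|F_{l}|\le2^{1-j}Q^{l}$, so all these products together cost $O(t2^{-j/2}Q^{t}N^{2})=O(Q^{t}N^{2})$.

The second sum now has the form $\sum_{w\in\W(t,j)}c_{w}v_{w}$, where the $c_{w}$ are known $N\times N$ matrices. We apply Proposition \ref{prop:eval} to each of the $N^{2}$ matrix positions, and add the result to the first sum.
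\end{proof}

\begin{thm}\label{thm:transfer}
Let $0<\beta<\beta_{0}<1/2$. Suppose that, over the algebraic closure of $\F$,
\[
\bR\mm{m,\lceil m^{\beta_{0}}\rceil,m}\le(1+o(1))m^{2}
\]
along an unbounded sequence of integers $m$. Then $\ops\mm{n,\lfloor n^{\beta}\rfloor,n}=O(n^{2})$ over $\F$.
\end{thm}

\begin{proof}
Choose $\theta$ with $\beta(1+8C\theta)\le\beta_{0}$. Choose $m$ in the sequence so large that Lemma \ref{lem:pres} applies and $k=\lceil m^{\beta_{0}}\rceil\le\sqrt{m}$. We obtain a $\theta$-presentation of one fixed product $\mm{m^{t},k^{t},m^{t}}$. It has finitely many coefficients, so it is defined over a finite extension $\F'$ of $\F$. Proposition \ref{prop:algo} gives the bound over $\F'$. In coordinates with respect to a basis of $\F'$ containing $1$, each operation of $\F'$ is a bounded number of operations of $\F$.
\end{proof}

\section{The range $\beta<1/2$}\label{sec:half}

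It remains to verify the hypothesis of Theorem \ref{thm:transfer}. Until Theorem \ref{thm:main} the field is algebraically closed. Theorem \ref{thm:known} is too weak for this purpose, because it allows a loss of $m^{o(1)}$. We therefore repeat the method of \cite{OAIa,Uzn26} using only degenerations whose efficiency tends to one. For other formulations of that method, in terms of values of tensors or of packings of polynomial products, see \cite{DLSW26,Pas26} and the references in \cite[\S1.4]{DLSW26}.

\subsection{The value of a bilinear map}
For $\mathbf a\in\mathbb N^{3}$ put $\M(\mathbf a)=\mm{2^{a_{1}},2^{a_{2}},2^{a_{3}}}$.

\begin{defn}
A vector $\mathbf v\in\mathbb R^{3}$ with $v_{1}+v_{3}\le\log|T|$ is a \emph{rate} of $T$ if for all large $t$ there is a degeneration
\begin{equation}\label{eq:rate}
2^{r}\odot\big(T^{\ot t}\ot\M(\mathbf a)\big)\unrhd L\odot\M(\mathbf b)
\end{equation}
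of efficiency $1-o(1)$, with $r=O(t)$, $\mathbf a=O(t)$ and $\mathbf b-\mathbf a=t\mathbf v+o(t)$. The \emph{value} $V(T)$ is the supremum of $v_{2}$ over all rates, and $\hV(T)=|T|\,V(T)$.
\end{defn}

The following changes to \eqref{eq:rate} preserve its efficiency; we call them \emph{adjustments}. We can add the same vector of $\mathbb N^{3}$ to $\mathbf a$ and $\mathbf b$. We can lower $b_{2}$. We can raise $r$ by one and, in exchange, either double $L$ or raise one of $b_{1},b_{3}$ by one.

\begin{lem}\label{lem:value}
The value has the following properties.
\begin{enumerate}
\item $V\mm{1,1,1}\ge0$ and $V(T\op)=V(T)$. If $S\unrhd T$ and $|S|=|T|$, then $V(S)\ge V(T)$.
\item $V(T\ot\M(\mathbf c))=V(T)+c_{2}$.
\item If $T=\sum_{i}T_{i}$ is a sum along $x$ and all $V(T_{i})\ge0$, then $\hV(T)\ge\sum_{i}\hV(T_{i})$.
\item If $T=\sum_{i}T_{i}$ is a sum along $z$ and all $V(T_{i})\ge0$, then $2^{V(T)}\ge\sum_{i}2^{V(T_{i})}$.
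\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is immediate. For (2), a vector $\mathbf v$ is a rate of $T$ if and only if $\mathbf v+\mathbf c$ is a rate of $T\ot\M(\mathbf c)$. In one direction we tensor \eqref{eq:rate} with $\M(t\mathbf c)$, and in the other we absorb $\M(t\mathbf c)$ into $\M(\mathbf a)$.

For (3) and (4) we may assume that there are at least two summands. Choose a rate $\mathbf v^{i}$ of each $T_{i}$. Let $p$ be the probability vector with $p_{i}$ proportional to $|T_{i}|$ in case (3), and to $2^{v^{i}_{2}}$ in case (4).

The power $T^{\ot t}$ is a sum, along the same leg, of the maps $T_{w}=T_{w_{1}}\ot\dots\ot T_{w_{t}}$. We keep the words $w$ in which every letter $i$ occurs $t_{i}$ times with $|t_{i}-p_{i}t|\le t^{2/3}$. Their number is $M=2^{tH(p)+o(t)}$. In case (3) they carry a fraction $1-o(1)$ of the outputs, by the law of large numbers. In case (4) all outputs are kept.

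Apply Lemma \ref{lem:sep} with $N$ a power of $2$ such that $tM\le N<2tM$ in case (3), and $M/(2t)<N\le M/t$ in case (4). This step has efficiency $N/(M+N-1)$ in the first case and $M/(M+N-1)$ in the second. In both cases
\begin{equation}\label{eq:separated}
(M+N-1)\odot T^{\ot t}\unrhd\bigoplus_{w}T_{w}\ot D_{N}
\end{equation}
has efficiency $1-o(1)$, and $\log N=tH(p)+o(t)$.

For each kept word, tensor together the degenerations \eqref{eq:rate} for the powers $T_{i}^{\ot t_{i}}$. This gives
\[
2^{r}\odot\big(T_{w}\ot\M(\mathbf a)\big)\unrhd L_{w}\odot\M(\mathbf b),\qquad\mathbf b-\mathbf a=t\sum_{i}p_{i}\mathbf v^{i}+o(t),
\]
with efficiency $1-o(1)$ and $r,\mathbf a=O(t)$, all uniformly in $w$. By adjustments we make first $\mathbf a$, then $\mathbf b$, and then $r$ independent of $w$; the second step changes $\mathbf b$ by $o(t)$. Together with \eqref{eq:separated}, this shows that $K=(M+N-1)2^{r}$ copies of $T^{\ot t}\ot\M(\mathbf a)$ degenerate to copies of $\M(\mathbf b)\ot D_{N}$ with efficiency $1-o(1)$. We may replace $K$ by a power of $2$ between $tK$ and $2tK$, by forming groups of $K$ copies and discarding the remainder.

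In case (3) we have $\sum_{i}p_{i}\log|T_{i}|+H(p)=\log|T|$, so $\sum_{i}p_{i}\mathbf v^{i}+(0,0,H(p))$ is a rate of $T$. In case (4) we have $|T_{i}|=|T|$, so $\sum_{i}p_{i}\mathbf v^{i}+(0,H(p),0)$ is a rate, and its second coordinate is $\log\sum_{i}2^{v_{2}^{i}}$. Taking suprema completes the proof.
\end{proof}

\subsection{Polynomial multiplication}
Let $f$ and $g$ be polynomials in $X$ of degrees less than $u$ and $v$, and let $\phi$ be a linear form on the polynomials of degree less than $u+v-1$. We write $\Pi(u,v)$ for the trilinear form $\phi(fg)$. Fix distinct points $\tau_{1},\tau_{2},\dots$ of $\F$, and put
\[
P(u,\ell)=\sum_{i=1}^{\ell}f(\tau_{i})\,g_{i}\,\phi_{i},
\]
where $\deg f<u$ and the $g_{i},\phi_{i}$ are scalar variables. The two degenerations below are variants of those in \cite[\S4]{OAIa}. Both preserve the number of variables on every leg.

\begin{lem}\label{lem:poly}
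\begin{enumerate}
\item For all $N$ and $\ell$, the form $\Pi(u,v+1)\ot D_{N}$, with $D_{N}$ on the legs $g,\phi$, degenerates to a sum along $f$ of $N$ copies of $\Pi(u,v)$, $\lfloor N/\ell\rfloor$ copies of $P(u,\ell)$, and fewer than $\ell$ single terms $f(\tau)g'\phi'$.
\item If $\ell=u+v+w-1$, then $P(u,\ell)$ degenerates to a sum along $f$ of two forms. The first is $\Pi(u,v)$, and the second is isomorphic to $\Pi(u,w)$ with the legs $g$ and $\phi$ exchanged.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $\tau\in\F$ write $g=(X-\tau)\bar g+g'$, where $g'$ is a constant. Then
\[
fg=(X-\tau)\Big(f\bar g+g'\,\frac{f-f(\tau)}{X-\tau}\Big)+f(\tau)g'.
\]
Put $\bar\phi(h)=\phi((X-\tau)h)$ and $\phi'=\phi(1)$. Giving weight $1$ to $g'$ and weight $-1$ to $\phi'$ degenerates $\Pi(u,v+1)$ to $\bar\phi(f\bar g)+f(\tau)g'\phi'$, without changing $f$. Now $\Pi(u,v+1)\ot D_{N}$ is a sum along $f$ of $N$ copies of $\Pi(u,v+1)$. Apply this degeneration to each copy, letting $\tau$ run cyclically through $\tau_{1},\dots,\tau_{\ell}$.

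(2) By the Chinese remainder theorem, $P(u,\ell)$ is isomorphic to $\phi(fg\bmod\pi)$, where $\pi=\prod_{i\le\ell}(X-\tau_{i})$ and $\deg g<\ell$. In the monomial bases, give the weights $i,j,-r$ to $f_{i},g_{j},\phi_{r}$. Reduction modulo $\pi$ lowers degrees, so the form degenerates to $\sum_{i+j<\ell}f_{i}g_{j}\phi_{i+j}$.

Next give weight $1$ to $g_{j}$ for $j\ge v$, weight $-1$ to $\phi_{r}$ for $r\ge u+v-1$, and weight $0$ to the other variables. No monomial has negative weight, because $j<v$ implies $i+j<u+v-1$. The part of weight zero is
\[
\sum_{i<u,\ j<v}f_{i}\,g_{j}\,\phi_{i+j}+\sum_{i<u,\ r<w}f_{u-1-i}\,\phi_{u+v-1+r}\,g_{v+i+r},
\]
as required.
\end{proof}

We regard $P(u,\ell)$ as a bilinear map by taking $(f,g,\phi)$ as the legs $(x,y,z)$. It has $\ell$ outputs and rank $\ell$.

\begin{prop}\label{prop:quarter}
For every $u\ge1$ one has $V(P(u,4u-1))\ge\frac14\log\frac{4u+1}{5}$.
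\end{prop}

\begin{proof}
Let $A(u,v)$ be $\Pi(u,v)$ with $(f,g,\phi)=(x,y,z)$, and let $B(u,w)$ be $\Pi(u,w)$ with $(f,g,\phi)=(x,z,y)$. They have $u+v-1$ and $w$ outputs. By Lemma \ref{lem:value}(1) and (3), the single terms $f(\tau)g'\phi'$ and the maps $P(u,\ell)$, $A(u,1)=\mm{1,1,u}\op$ and $B(u,1)=\mm{1,u,1}$ have nonnegative value.

Apply Lemma \ref{lem:value}(1)--(3) to Lemma \ref{lem:poly}(1), divide by $N$, and let $N\to\infty$ through powers of $2$. For every $\ell$ this gives
\begin{equation}\label{eq:peel}
\begin{aligned}
\hV(A(u,v+1))&\ge\hV(A(u,v))+V(P(u,\ell)),\\
\hV(B(u,w+1))&\ge\hV(B(u,w))+V(P(u,\ell)).
\end{aligned}
\end{equation}
Here we argue by induction on $v$ and $w$, which shows at the same time that all these values are nonnegative. Put
\[
\sigma_{u}=\frac{\hV(A(u,u))+\hV(B(u,2u))}{4u-1}.
\]
Since $P(u+1,\ell)\unrhd P(u,\ell)$, Lemma \ref{lem:poly}(2) gives
\begin{equation}\label{eq:strip}
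V(P(u+1,4u-1))\ge V(P(u,4u-1))\ge\sigma_{u}.
\end{equation}

Now take $(f,g,\phi)=(z,x,y)$, so that $\Pi(w,u)$ becomes $B(u,w)$, and put $\ell=2u+w-1$. By Lemma \ref{lem:poly}(2), in this orientation $P(w,\ell)$ degenerates to a sum along $z$ of $B(u,w)$ and a map isomorphic to $B(u,w)\op$. Its value is therefore at least $1+V(B(u,w))$. Apply Lemma \ref{lem:poly}(1) and delete the single terms, which removes no output. Lemma \ref{lem:value}(2) and (4) give
\[
N\,2^{V(B(u+1,w))}\ge\big(N+2\lfloor N/\ell\rfloor\big)\,2^{V(B(u,w))}.
\]
Letting $N\to\infty$, we obtain
\begin{equation}\label{eq:gain}
V(B(u+1,w))\ge V(B(u,w))+\log\frac{2u+w+1}{2u+w-1}.
\end{equation}

By \eqref{eq:peel}, \eqref{eq:strip} and the identity $A(u+1,u)=A(u,u+1)\op$,
\[
\hV(A(u+1,u+1))\ge\hV(A(u,u))+2\sigma_{u},\qquad\hV(B(u,2u+2))\ge\hV(B(u,2u))+2\sigma_{u}.
\]
Add these and use \eqref{eq:gain} with $w=2u+2$. The result is
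\[
(4u+3)\sigma_{u+1}\ge(4u+3)\sigma_{u}+(2u+2)\log\frac{4u+3}{4u+1}.
\]
Since $(4u+3)^{2}\ge(4u+1)(4u+5)$, it follows that
\[
\sigma_{u+1}\ge\sigma_{u}+\frac12\log\frac{4u+3}{4u+1}\ge\sigma_{u}+\frac14\log\frac{4u+5}{4u+1}.
\]
These inequalities telescope. We conclude by $\sigma_{1}\ge0$ and \eqref{eq:strip}.
\end{proof}

\subsection{The bound $O(n^{2})$}

\begin{prop}\label{prop:border}
For every $0<\beta_{0}<1/2$ one has $\bR\mm{m,\lceil m^{\beta_{0}}\rceil,m}\le(1+o(1))m^{2}$ along an unbounded sequence of integers $m$.
\end{prop}

\begin{proof}
Fix $\beta_{1}$ with $\beta_{0}<\beta_{1}<1/2$. By Proposition \ref{prop:quarter}, for a large $u$ and $\ell=4u-1$ the map $P=P(u,\ell)$ has a rate $\mathbf v$ with $2v_{2}>\beta_{1}\log\ell$. The map $T=P\ot P\op$ has rank $|T|=\ell^{2}$. Tensoring \eqref{eq:rate} for $P$ with its opposite and adjusting, we get
\begin{equation}\label{eq:cycle}
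2^{r}\odot\big(T^{\ot t}\ot\M(\mathbf a)\big)\unrhd L\odot\big(\M(\mathbf a)\ot\M(\mathbf d)\big)
\end{equation}
with efficiency $1-o(1)$, where
\[
d_{1}=d_{3}=t\log\ell+o(t),\qquad d_{2}=2v_{2}t+o(t).
\]
The outputs on the right are linearly independent, so they are no more numerous than those on the left. Hence $L\le2^{O(t)}$. After enlarging $\mathbf a$, we may also assume that $\M(\mathbf a)$ is one of the products of Proposition \ref{prop:base}, with $s$ a constant multiple of $t$. Then $a_{1}=a_{3}$, and for some $G\le2^{O(t)}$ the rank of $G\odot\M(\mathbf a)$ is $1+o(1)$ times its number of outputs.

The factor $\M(\mathbf a)$ reappears on the right of \eqref{eq:cycle}, so we can apply that degeneration any fixed number $j$ of times. This gives
\[
G2^{jr}\odot\big(T^{\ot jt}\ot\M(\mathbf a)\big)\unrhd GL^{j}\odot\M(\mathbf a+j\mathbf d),
\]
again with efficiency $1-o(1)$. Write the right-hand side as $L'\odot\mm{m,k,m}$. Since $\mathbf a=O(t)$, we can fix $j$ so that $k\ge m^{\beta_{1}}$ for all large $t$. The rank of the left-hand side is $1+o(1)$ times its number of outputs. Therefore
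\[
\bR\big(L'\odot\mm{m,k,m}\big)\le L'\lambda
\]
for an integer $\lambda=(1+o(1))m^{2}$, and $L'\le m^{O(1)}$.

Finally we remove the direct sum, as in \cite{Sch81}. The last inequality gives
\[
\lambda\odot\big(L'\odot\mm{m,k,m}^{\ot i}\big)\unrhd L'\odot\mm{m,k,m}^{\ot(i+1)}.
\]
By induction, $L'\odot\mm{m^{i},k^{i},m^{i}}$ has border rank at most $L'\lambda^{i}$. Using it $L'$ times, we find
\[
\bR\mm{L'm^{i},k^{i},L'm^{i}}\le(L')^{2}\lambda^{i}=(1+o(1))(L'm^{i})^{2}
\]
for every fixed $i$, as $t\to\infty$. Since $L'\le m^{O(1)}$ and $\beta_{1}>\beta_{0}$, we can fix $i$ so that $k^{i}\ge(L'm^{i})^{\beta_{0}}$ for all large $t$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\F$ be any field and let $0<\beta<1/2$. Then
\[
\ops\mm{n,\lfloor n^{\beta}\rfloor,n}=\Theta(n^{2}),
\]
with constants depending only on $\F$ and $\beta$.
\end{thm}

\begin{proof}
For the upper bound, choose $\beta_{0}$ between $\beta$ and $1/2$ and combine Proposition \ref{prop:border} with Theorem \ref{thm:transfer}. For the lower bound, the $n^{2}$ outputs are distinct and none of them is an input.
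\end{proof}

\section{Other shapes and the endpoint}\label{sec:final}

Since all operations have been counted, the bound carries over to the products in which the large matrix is an input.

\begin{cor}\label{cor:shapes}
Over any field and for $0<\beta<1/2$, an $n\times n$ matrix can be multiplied by $\lfloor n^{\beta}\rfloor$ vectors, on either side, with $O(n^{2})$ operations.
\end{cor}

\begin{proof}
Put $k=\lfloor n^{\beta}\rfloor$ and let $X,Y,Z$ be matrices of variables of sizes $n\times k$, $k\times n$ and $n\times n$. By Theorem \ref{thm:main}, the polynomial $\operatorname{tr}(XYZ)$ can be computed with $O(n^{2})$ operations. By the theorem of Baur and Strassen \cite{BS83}, all first partial derivatives of a polynomial can be computed at a constant times the cost of the polynomial. The derivatives with respect to $Y$ and $X$ are the entries of $ZX$ and $YZ$.
\end{proof}

Our results concern arithmetic circuits. We have not considered bit complexity or the time needed to construct the circuits, and the constants are far too large for practical use. The proof gives no bound on these constants as $\beta\to1/2$, so the endpoint $\beta=1/2$ remains open. A lower bound excluding $n^{2+o(1)}$ operations for $\beta>1/2$ has recently been claimed; see the introduction of \cite{Rec26}. We do not use it, but if it is correct, then the endpoint is the only exponent left undecided.

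\appendix

\section{A sparse matrix that corrects erasures}\label{app:expander}

The following is the usual random construction of an expander, combined with decoding by unique neighbours; compare \cite{Spi96}.

\begin{lem}\label{lem:expander}
For every $G\ge72$ there is a $G\times\lfloor G/8\rfloor$ matrix $E$ of nonnegative integers, with all row sums equal to $4$, that has the following property over every field. For each set $B$ of at most $10^{-5}G$ rows, there is a program with $O(|B|)$ linear operations that maps $c\in\F^{B}$ to a vector $g$ with $(Eg)_{i}=c_{i}$ for all $i\in B$.
\end{lem}

\begin{proof}
Put $G'=\lfloor G/8\rfloor\ge G/9$. Let each row choose four columns independently and uniformly, and let $E$ record the multiplicities. For $1\le b\le10^{-5}G$, the probability that some $b$ rows choose at most $2b$ distinct columns is at most
\[
\binom{G}{b}\binom{G'}{2b}\Big(\frac{2b}{G'}\Big)^{4b}\le\Big(\frac{4e^{3}Gb}{(G')^{2}}\Big)^{b}\le10^{-b}.
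\]
These probabilities have sum less than one. So we can fix $E$ such that every nonempty set $B$ of at most $10^{-5}G$ rows meets more than $2|B|$ columns.

The entries in the rows of $B$ add up to $4|B|$. Hence some column $l$ has entry $1$ in one row $i\in B$ and entry $0$ in the other rows of $B$. By induction, find $g$ for $B\setminus\{i\}$. Then add $c_{i}-(Eg)_{i}$ to $g_{l}$. This takes $O(1)$ operations, corrects row $i$, and does not affect the other rows of $B$.
\end{proof}

\section{Kronecker powers are not rigid}\label{app:kron}

Statements of this kind are due to Alman and Williams \cite{AW17} for the Walsh--Hadamard matrix, and to Alman \cite{Alm21} and Kivva \cite{Kiv21} in general. We include a proof of the form that we need.

\begin{lem}\label{lem:kron}
For every $Q\ge2$ there are $c>0$ and $t_{0}$ with the following property. If $D$ is an invertible $Q\times Q$ matrix over a field and $t\ge t_{0}$, then $D^{\ot t}=S+R$, where $S$ has at most $2^{t}$ nonzero entries in each row and $R$ has rank at most $2^{-ct}Q^{t}$.
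\end{lem}

\begin{proof}
By Gaussian elimination, $D$ is the product of a diagonal matrix and at most $Q^{2}$ matrices $J$ that differ from the identity in one off-diagonal entry $(a,b)$. Choose $0<\eta<1/4$ with $Q^{2}H(2\eta)\le1$, where $H$ is the binary entropy.

The entry $(w,w')$ of $J^{\ot t}$ vanishes unless $w'$ arises from $w$ by changing some letters $a$ into $b$. Call a word exceptional if its number of letters $a$ differs from $t/Q$ by more than $\eta t$. By Hoeffding's inequality there are at most $2e^{-2\eta^{2}t}Q^{t}$ exceptional words. The entries of $J^{\ot t}$ in exceptional rows or columns thus form a matrix of rank at most $4e^{-2\eta^{2}t}Q^{t}$. The other entries form a matrix with at most $\sum_{i\le2\eta t}\binom{t}{i}\le2^{H(2\eta)t}$ nonzero entries in each row.

In the identity
\[
(S_{1}+R_{1})(S_{2}+R_{2})=S_{1}S_{2}+\big(R_{1}(S_{2}+R_{2})+S_{1}R_{2}\big)
\]
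the bounds on row sparsity multiply and the bounds on rank add. So $D^{\ot t}=S+R$, where $S$ has at most $2^{Q^{2}H(2\eta)t}\le2^{t}$ nonzero entries in each row and $R$ has rank at most $4Q^{2}e^{-2\eta^{2}t}Q^{t}$. We may take $c=\eta^{2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alm21} J. Alman, \emph{Kronecker products, low-depth circuits, and matrix rigidity}, STOC 2021.

\bibitem{AV26} J. Alman and V. Vassilevska Williams, \emph{Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs}, arXiv:2610.06783.

\bibitem{AW17} J. Alman and R. Williams, \emph{Probabilistic rank and matrix rigidity}, STOC 2017.

\bibitem{AMS12} N. Alon, A. Moitra and B. Sudakov, \emph{Nearly complete graphs decomposable into large induced matchings and their applications}, STOC 2012.

\bibitem{ABZ26} A. Amanov, M. van den Berg and J. Zuiddam, \emph{Multiplying matrices via polynomials: exposition and barriers}, arXiv:2610.30054.

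\bibitem{BS83} W. Baur and V. Strassen, \emph{The complexity of partial derivatives}, Theoret. Comput. Sci. \textbf{22} (1983).

\bibitem{Bin80} D. Bini, \emph{Relations between exact and approximate bilinear algorithms. Applications}, Calcolo \textbf{17} (1980).

\bibitem{BD76} R. W. Brockett and D. Dobkin, \emph{On the number of multiplications required for matrix multiplication}, SIAM J. Comput. \textbf{5} (1976).

\bibitem{BCS97} P. B\"urgisser, M. Clausen and M. A. Shokrollahi, \emph{Algebraic complexity theory}, Springer, 1997.

\bibitem{CKSU05} H. Cohn, R. Kleinberg, B. Szegedy and C. Umans, \emph{Group-theoretic algorithms for matrix multiplication}, FOCS 2005.

\bibitem{Cop82} D. Coppersmith, \emph{Rapid multiplication of rectangular matrices}, SIAM J. Comput. \textbf{11} (1982).

\bibitem{Cop97} D. Coppersmith, \emph{Rectangular matrix multiplication revisited}, J. Complexity \textbf{13} (1997).

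\bibitem{DLSW26} M. L. Do\u{g}an, V. Lysikov, K. Sakabe and M. Walter, \emph{Tensor value and the 9/4 bound for matrix multiplication}, arXiv:2611.09716.

\bibitem{FVY15} A. Fazeli, A. Vardy and E. Yaakobi, \emph{Codes for distributed PIR with low storage overhead}, ISIT 2015.

\bibitem{KL26} S. R. Karingula and S. Lovett, \emph{A simplified proof of polynomial improvements for 3SUM and APSP}, arXiv:2610.15663.

\bibitem{Kiv21} B. Kivva, \emph{Improved upper bounds for the rigidity of Kronecker products}, MFCS 2021.

\bibitem{LG12} F. Le Gall, \emph{Faster algorithms for rectangular matrix multiplication}, FOCS 2012.

\bibitem{LU18} F. Le Gall and F. Urrutia, \emph{Improved rectangular matrix multiplication using powers of the Coppersmith--Winograd tensor}, SODA 2018.

\bibitem{Lu26} H. L\"u, \emph{Polynomial separation of a shared tensor leg and matrix multiplication in arbitrary characteristic}, arXiv:2610.18914.

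\bibitem{OAIa} OpenAI, \emph{An upper bound of 9/4 for the matrix multiplication exponent}, preprint, 2026, github.com/openai/math.

\bibitem{OAIb} OpenAI, \emph{Complex matrix multiplication below 2.258 and rectangular bounds}, preprint, 2026, github.com/openai/math.

\bibitem{Opt26} \emph{Optimal bilinear complexity for thin rectangular matrix multiplication}, arXiv:2612.07975.

\bibitem{Pan80} V. Ya. Pan, \emph{New fast algorithms for matrix operations}, SIAM J. Comput. \textbf{9} (1980).

\bibitem{Pas26} R. Pass, \emph{Matrix multiplication from polynomial packings: a constructive and elementary proof of $\omega\le9/4$}, arXiv:2610.28627.

\bibitem{Rec26} \emph{Rectangular $k$-wise matrix multiplication, triangle listing, and unified fine-grained refutations}, arXiv:2612.27091.

\bibitem{Sch81} A. Sch\"onhage, \emph{Partial and total matrix multiplication}, SIAM J. Comput. \textbf{10} (1981).

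\bibitem{Spi96} D. A. Spielman, \emph{Linear-time encodable and decodable error-correcting codes}, IEEE Trans. Inform. Theory \textbf{42} (1996).

\bibitem{Uzn26} P. Uzna\'nski, \emph{Rectangular matrix multiplication from polynomial products}, arXiv:2610.10494.

\bibitem{VXXZ24} V. Vassilevska Williams, Y. Xu, Z. Xu and R. Zhou, \emph{New bounds for matrix multiplication: from alpha to omega}, SODA 2024.

\bibitem{Wil14} R. Williams, \emph{Faster all-pairs shortest paths via circuit complexity}, STOC 2014.

\end{thebibliography}

\end{document}
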